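\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Dfi}{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\dist}{\operatorname{dist}}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\p{\partial}

\begin{document}
\title{Area-minimizing hypersurfaces converging logarithmically to their tangent cones.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract }: {\it We construct area-minimizing hypersurfaces in a ball of $\R^9$, with one singular point, whose rescaled distance to the tangent cone at scale $\rho$ is comparable to $1/|\log\rho|$. The tangent cone is $C\times\R$, where $C$ is the cone over $S^3\times S^3$ or over $S^2\times S^4$. These are the minimal hypersurfaces modelled on the non-integrable Jacobi field of $C\times\R$ whose existence was left open by Sz\'ekelyhidi. We also prove that this is the only slow rate: for every $k\ge1$, an area-minimizing hypersurface converging to $C\times\R^k$ does so either at least as fast as a power of $\rho$, or exactly like $1/|\log\rho|$. In the second case, if $k=1$, the singularity is isolated and has a universal asymptotic profile.}

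\medskip
\noindent{\bf Math. Class. 49Q05, 49Q20, 53A10, 35B40}

\section{Introduction}

This work is concerned with the following question: can an area-minimizing hypersurface of Euclidean space approach its tangent cone more slowly than every power of the radius?\\

For a multiplicity one tangent cone with an isolated singularity, Allard and Almgren \cite{AA} obtained a power rate when the Jacobi fields of the link are integrable. Simon \cite{Si1} proved uniqueness of the tangent cone without integrability, by an argument which gives only a logarithmic rate. Adams and Simon \cite{AS} showed that logarithmic convergence does occur, for minimal submanifolds, when integrability fails and a sign condition holds. To our knowledge their method has produced no area-minimizing example of codimension one, for lack of a non-integrable minimizing hypercone with smooth link.\\

Non-integrable hypercones do exist among cylinders. Let
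\[
C_{p,q}:=\{x=(x',x'')\in\R^{p+1}\times\R^{q+1}\ :\ q|x'|^2=p|x''|^2\}\ .
\]
For $p+q\ge7$ the convergence to a multiplicity one tangent cone $C_{p,q}\times\R^k$ has a power rate (\cite{Si2}, \cite[Theorem 1.2]{Sz1}). Two minimizing quadratic cones remain, $C_{3,3}$ and $C_{2,4}$. Writing $r=|x|$, and $y$ for the coordinate of $\R$, their products with $\R$ carry the degree one Jacobi field
\[
\phi=y^3r^{-2}-y\ ,
\]
which is not tangent to a family of minimal cones. These two cylinders are nevertheless unique tangent cones, by work of Sz\'ekelyhidi \cite{Sz1} and of Firester, Tsiamis and Wang \cite{FTW}. In \cite{Sz1}, minimal hypersurfaces modelled on $\phi$ are built on long but finite annuli. In \cite{Sz2}, singular minimal hypersurfaces are built on Jacobi fields of degree larger than one, and are shown to minimize when the degree is large. The introduction of \cite{Sz2} singles out the construction on $\phi$, in a full neighborhood of the origin, as expected but not available. We give such a construction, and our hypersurfaces are area-minimizing.\\

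From now on $C$ is $C_{3,3}$ or $C_{2,4}$, $G:=O(p+1)\times O(q+1)$ and $\CC:=C\times\R^k\subset\R^8\times\R^k$ with $k\ge1$. We use the following known facts.

\begin{Prop}(\cite{BDG}, \cite{HS}, \cite[Proposition 3.3]{Sz1}, \cite[Proposition 1]{FTW})
\label{pr-leaf}
Each side of $C$ is foliated by the dilations of a smooth $G$-invariant area-minimizing hypersurface $H_\pm$, which is transverse to the rays from the origin. With a suitable normalization, $H_\pm$ is, outside a compact set, the normal graph over $C$ of
\[
\pm\left(r^{-2}+b_\pm\,r^{-3}\right)+O(r^{-5})\ ,\qquad\mbox{where}\qquad\beta:=-\frac{b_++b_-}{2}>0\ .
\]
\hfill$\Box$
\end{Prop}

A {\it minimizing boundary} is the boundary $M=\p E$ of a set $E$ of least perimeter in an open set (see \cite{Gi}). We say that $M$ {\it converges to $\CC$} at the origin if $\rho^{-1}E$ converges in $L^1_{loc}$ to one side of $\CC$ as $\rho\to0$. We put
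\[
d_M(\rho):=\rho^{-1}\sup_{M\cap B_\rho}\dist(\cdot,\CC)\ ,\qquad\Theta_M(\rho):=\rho^{-k-7}\,{\mathcal H}^{k+7}(M\cap B_\rho)\ .
\]
The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive multiplicative constants. Our main result is the following.

\begin{Th}
\label{th-1}
Let $C=C_{3,3}$ or $C_{2,4}$. There is a $G$-invariant minimizing boundary $M$ in a ball of $\R^9$, smooth away from the origin, which converges to $C\times\R$ at the origin and satisfies
\[
d_M(\rho)\asymp\frac1{|\log\rho|}\qquad\mbox{as }\rho\to0\ .
\]
\hfill$\Box$
\end{Th}

The products $M\times\R^{k-1}$ are examples in all higher dimensions. So, among the cylinders $C_{p,q}\times\R^k$ over minimizing quadratic cones, slow convergence is possible exactly when $p+q=6$. The next theorem, which assumes no symmetry, shows that no other slow rate occurs.

\begin{Th}
\label{th-2}
Let $M$ be a minimizing boundary converging to $\CC=C\times\R^k$ at the origin. Then one of the following holds as $\rho\to0$.
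\begin{itemize}
\item[i)] $d_M(\rho)\lesssim\rho^{1/15}$.
\item[ii)] $d_M(\rho)\asymp|\log\rho|^{-1}$ and $\Theta_M(\rho)-\Theta_M(0^+)\gtrsim|\log\rho|^{-7}$.
\end{itemize}
If $k=1$ and ii) holds, the origin is an isolated singular point. Moreover, after possibly changing $y$ into $-y$,
\be
\label{profile}
\frac{M-(0,y)}{\ell(y)}\ \longrightarrow\ H_\pm\times\R\quad\mbox{as }y\to0^\pm\ ,\qquad\mbox{where}\quad\ell(y):=\frac{3\pi}{8\beta}\,\frac{|y|}{\big|\log|y|\big|}\ ,
\ee
smoothly on compact sets.\hfill$\Box$
\end{Th}

The exponent $1/15$ is not meant to be optimal. The mechanism behind both theorems is the following. At first order the amplitude $a$ of $\phi$ does not depend on the scale. The next term is produced in a thin tube around $\{0\}\times\R^k$ and has a sign. For $k=1$ it leads to the law $da/dt\simeq-\frac{8\beta}{\pi}\,a|a|^{1/3}$, where $t=-\log\rho$.\\

Several ingredients come from earlier work. Measuring the distance to $\CC$ with the foliation, and proving non-concentration with barriers made of leaves, are ideas of \cite{Sz1}; Proposition~\ref{pr-first} is a variant of the estimate proved there. The term of order $4/3$ was found in \cite{Sz1} and \cite{FTW} on glued smoothings of the link; we compute it directly on an arbitrary minimizer. The three-scale argument in Section 3.1 is that of \cite{Si1}. Theorem~\ref{th-1} is obtained by topological shooting in the manner of Wa\.zewski, as used for mean curvature flow near Simons' cones in \cite{Ve}. Here we shoot with solutions of a Plateau problem, which are not known to be unique. Lemma~\ref{lm-unique} is what makes this possible.

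Uniqueness of the tangent cone $C_{3,3}\times\R^k$ for all $k$ is proved in the recent preprint \cite{U}; see also \cite{V} and \cite{HaS} for recent work on cylindrical singularities. We know these three preprints only in part and cannot exclude an overlap with them. No result from them is used below.

\section{Notations and preliminary results.}

Points of $\R^8\times\R^k$ are written $z=(x,y)$, and the {\it spine} is the set $\{r=0\}$. We denote by $\Sigma$ the link of $C$, and by $L=\Delta+|A|^2$ the Jacobi operator of a minimal hypersurface.

\subsection{The foliation and a strict supersolution.}

Let $H(0):=C$ and $H(\pm a):=a^{1/3}H_\pm$ for $a>0$. For $r\gg|a|^{1/3}$ the leaf $H(a)$ is the graph of
\be
\label{leaf}
a\,r^{-2}-F(a)\,r^{-3}+O(a^2r^{-5})\ ,\qquad F(\pm a):=\mp\,b_\pm\,a^{4/3}\quad\mbox{for }a\ge0\ .
\ee
By elliptic estimates this expansion can be differentiated in $r$. The odd part of $F$ is $\beta\,a|a|^{1/3}$.

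Define $T(x)=a$ for $x\in H(a)$. We also view $T$ as a function on $\R^8\times\R^k$. It is homogeneous of degree 3. If $u$ is the signed distance to $C$, then
\be
\label{T1}
|T|\lesssim r^3\ ,\qquad|T|\asymp r^2|u|\ ,\qquad T=(1+o(1))\,r^2u\quad\mbox{as }u/r\to0\ .
\ee
Away from $C$ we have
\be
\label{T2}
|\nabla T|\asymp r^2\ ,\qquad|\Delta T|\lesssim r^4/|T|\ .
\ee
By homogeneity it suffices to check this on $H_\pm$. Let $\nu=\nabla T/|\nabla T|$. The function $\zeta:=|x\cdot\nu|$ is a positive Jacobi field on $H_\pm$, asymptotic to $3r^{-2}$, and Euler's identity gives $|\nabla T|=3/\zeta$. The leaves being minimal, $\Delta T=\p_\nu|\nabla T|$. The tangential derivatives of $|\nabla T|$ are $O(r)$, so Euler's identity for $|\nabla T|$ gives $\zeta\,|\p_\nu|\nabla T||\lesssim r^2$. This proves (\ref{T2}). The principal curvatures along the orbits of $G$ also show that $|A|\ge1/r$ on every leaf.

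\begin{Lma}
\label{lm-super}
There is a positive continuous function $\Psi$ on $\R^8\setminus\{0\}$, homogeneous of degree $-5/2$ and equal to $r^{-5/2}$ on $C$, whose restriction to each leaf is smooth and satisfies $L\Psi<0$.\hfill$\Box$
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-super}.} (Compare \cite[Lemma 5.7]{Sz1}.) On $C$ we have $Lr^{-5/2}=-r^{-9/2}/4$. On $H_\pm$ let $s$ be the intrinsic distance to the singular orbit of $G$, and let $V(s)$ be the 6-dimensional volume of the orbit. Set
\[
\Psi(s):=\zeta(s)\int_s^\infty\frac1{V\zeta^2}\left(\int_0^t\frac{V\,\zeta\,r^{-9/2}}4\right)dt\ .
\]
For invariant $f$ we have $L(\zeta f)=(V\zeta)^{-1}(V\zeta^2f')'$, hence $L\Psi=-r^{-9/2}/4$. Since $V\sim c\,r^6$ and $\zeta\sim3r^{-2}$, we have $\Psi\sim r^{-5/2}$ at infinity. The homogeneous extension is therefore continuous across $C$.\hfill$\Box$

\subsection{Jacobi fields on the cylinder.}

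We only consider Jacobi fields $U$ on $\CC$ for which $r^2U$ is locally bounded. They solve
\[
U_{rr}+6r^{-1}U_r+\Delta_yU+r^{-2}(\Delta_\Sigma+6)U=0\ .
\]
Write $U=r^{-2}h(r,y)+U^\perp$, where $U^\perp$ has mean zero on $\Sigma$. Then
\[
{\mathcal D}h:=h_{rr}+2r^{-1}h_r+\Delta_yh=0\ .
\]
We regard functions of $(r,y)$ as functions on $\R^3\times\R^k$ which are radial in the first factor. Then ${\mathcal D}$ is the Laplacian, and $d\mu:=r^2\,dr\,dy$ is a multiple of the Lebesgue measure. Being locally bounded, $h$ is harmonic across the spine.

The eigenvalues of $-\Delta_\Sigma$ are $0$, $6$, $12$ and numbers $\ge15$. Hence $\|U^\perp\|_{L^2(\Sigma)}$, regarded as a function on $\R^7\times\R^k$, is subharmonic away from the spine. As it is $O(r^{-2})$, a cut-off argument shows that it is subharmonic across the spine. With interior estimates at scale $r$, it follows that $U^\perp$ is locally bounded. So $r^2U$ extends continuously to the spine with the value $h(0,y)$, and
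\be
\label{L2}
\sup_{B_{1/2}}r^2|U|\lesssim\|U\|_{L^2(\CC\cap B_1)}\ .
\ee

By separation of variables (\cite[Appendix 1]{Si2}, \cite[Section 2]{Sz1}), a field $U$ on a ball centered at $0$ is a sum of homogeneous Jacobi fields, and those of different degrees are orthogonal on each sphere. The degrees are $\gamma+l$, where $l\ge0$ is an integer, $\gamma>-5/2$, and $\gamma(\gamma+5)+6$ is an eigenvalue of $-\Delta_\Sigma$. They therefore lie in
\be
\label{degrees}
\{-2,-1,0,1\}\cup[7/5,+\infty)\ .
\ee
The fields of degree one are the $U_A+r^{-2}h_P$. Here $U_A=Az\cdot\nu$ with $A\in\mathfrak{so}(8+k)$, $P$ is a cubic form on $\R^k$, and
\[
h_P:=P-r^2\,\Delta_yP/6\ .
\]
The fields $U_A$ have mean zero on $\Sigma$.

\subsection{First order approximation up to the spine.}

\begin{Dfi}
Let $E_0:=\{T<0\}$. A set $E$ is $e$-flat in an open set if, in that open set, $\{T<-e\}\subset E\subset\{T\le e\}$.\hfill$\Box$
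\end{Dfi}

In a ball centered on the spine, the sets $\{T>e\}$ and $\{T<-e\}$ are connected. So, when $e$ is small and $E$ is $L^1$-close to $E_0$, flatness in such a ball just means $|T|\le e$ on $\p E$.

Let $M_i=\p E_i$ be minimizing boundaries which are $Ke_i$-flat in $B_1$, with $K$ fixed and $e_i\to0$. We apply $\ep$-regularity and Schauder estimates at scale $r$. They give $R_0$ such that, in any smaller ball and for $r\ge R_0e_i^{1/3}$, $M_i$ is the graph over $\CC$ of a function $u_i$ with
\be
\label{graph}
|u_i|+r|\nabla u_i|+r^2|\nabla^2u_i|\lesssim e_i\,r^{-2}\ .
\ee
Along a subsequence, $u_i/e_i$ converges smoothly away from the spine to a Jacobi field $U=r^{-2}h+U^\perp$ with $r^2|U|\le K$. We call $U$ the {\it blow-up of $E_i$ with respect to $e_i$}. The convergence holds up to the spine in the following sense.

\begin{Prop}
\label{pr-first}
If $z_i\in M_i$ and $z_i\to z\in B_1$, then $T(z_i)/e_i\to(r^2U)(z)$. If $y_i\to y$ with $|y|<1$, then
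\be
\label{core}
e_i^{-1/3}\big(M_i-(0,y_i)\big)\ \longrightarrow\ H\big(h(0,y)\big)\times\R^k\ ,
\ee
smoothly near the regular points of the limit.\hfill$\Box$
\end{Prop}

The proof relies on the following barrier, which is allowed to cross the cone.

\begin{Lma}
\label{lm-barrier}
Let $\psi(y)$ be smooth and let $O:=\{T(x)\ge e\,\psi(y)^3\}$. There are $\Lambda,e_*>0$, depending only on a bound for the $C^2$ norm of $\psi$ on $\{|y|\le2\}$, with the following property. If $0<e<e_*$ and $M$ is a minimizing boundary in $B_1$, then the restriction of $\dist(\cdot,O)$ to $M$ has no local minimum with value $\Lambda e$.\hfill$\Box$
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-barrier}.} Let $z\in M$ be such a minimum, let $d=\Lambda e$, and let $w=(x,y)$ be a point of $O$ nearest to $z$. It lies on $S:=\{T=f\}$, where $f:=e\psi^3$. Near $z$, $M$ misses the ball $B_d(w)$. Its tangent cones at $z$ thus lie in a half-space, and $z$ is a regular point.

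We have $x\ne0$. Otherwise $\psi(y)=0$, so $f$ vanishes to third order at $y$. Then $O$ contains, near $w$, an open cone with vertex $w$ together with the opposite cone. This is impossible because $O$ misses $B_d(z)$.

We claim that the mean curvature and the second fundamental form of $S$ at $w$ satisfy
\be
\label{HS}
|{\mathbf H}_S|\lesssim e\,|\psi|\,r^{-2}\ ,\qquad|A_S|\gtrsim r^{-1}\ .
\ee
If $\psi(y)=0$, then by (\ref{leaf}) $S$ agrees with $\CC$ to second order at $w$, and (\ref{HS}) holds. Otherwise $S$ is smooth near $w$. With $W^2:=|\nabla T|^2+|\nabla f|^2$, the minimality of the leaves gives
\[
W^3\,|{\mathbf H}_S|=\big|\,|\nabla f|^2\Delta T-W^2\Delta f+\nabla^2f(\nabla f,\nabla f)\big|\ .
\]
We have $|\nabla f|\lesssim e\psi^2$, $|\nabla^2f|\lesssim e|\psi|$ and $|T|=e|\psi|^3$. So (\ref{T2}) gives the first bound. Since $e|\psi|^3\lesssim r^3$, we also have $|\nabla f|\lesssim e^{1/3}|\nabla T|$. The normal of $S$ is therefore close to the normal of the leaf through $w$, which is contained in $S$. This gives the second bound.

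Lemma~\ref{lma-1}, (\ref{HS}) and the inequality $e|\psi|^3\lesssim r^3$ now give
\[
\min\left(\frac{\Lambda e}{r^2},\frac1r\right)\lesssim|{\mathbf H}_S|\lesssim\min\left(\frac e{r^2},\frac{e^{2/3}}r\right)\ .
\]
This is false for $\Lambda$ large and $e$ small.\hfill$\Box$

\medskip
\noindent{\bf Proof of proposition~\ref{pr-first}.} Away from the spine the first statement follows from (\ref{T1}). Let $z=(0,y_0)$ and $0<\ep<1$. Choose a small $\delta$ such that $h(0,y)\le h(0,y_0)+\ep$ for $|y-y_0|\le\delta$. For $t\ge0$ set
\[
\psi_t(y):=\big(h(0,y_0)+2\ep\big)^{1/3}+K_1|y-y_0|^2+t\ ,\qquad O_t:=\{T\ge e_i\psi_t^3\}\ ,
\]
with the real cube root. Fix $K_1$ such that $\psi_0^3\ge K+1$ for $|y-y_0|=\delta$, and $t_0$ such that $\psi_{t_0}^3\ge K+1$ everywhere. Lemma~\ref{lm-barrier} gives one $\Lambda$ for all $t\in[0,t_0]$. Let $Z:=\{r\le\delta',\ |y-y_0|\le\delta\}$. For $\delta'$ small, and then $i$ large, the following two facts hold.
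\begin{itemize}
\item[a)] On $M_i\cap Z\cap\{r=\delta'\}$ we have $T/e_i\le h(0,y)+\ep/2\le\psi_t^3-\ep/2$. This follows from the continuity of $r^2U$.
\item[b)] At a point of $Z$ within distance $\Lambda e_i$ of $O_t$, $t\in[0,t_0]$, we have $T/e_i\ge\psi_t^3-\ep/4$. This follows from $|\nabla T|\lesssim r^2$.
\end{itemize}
The function $d(t):=\dist(M_i\cap Z,O_t)$ is continuous. By b) and flatness, $d(t_0)>\Lambda e_i$. Suppose $d(t)=\Lambda e_i$ for some $t\in[0,t_0]$. By a), b) and flatness, this distance is not attained on $\p Z$, which contradicts Lemma~\ref{lm-barrier}. Hence $d(0)>0$, and $\limsup T(z_i)/e_i\le h(0,y_0)+2\ep$. Exchanging the two sides of $C$ gives the lower bound. This proves the first statement.

Consequently, any limit of the sets $e_i^{-1/3}(E_i-(0,y_i))$ is $K$-flat and has its boundary in $H(h(0,y))\times\R^k$. So it equals $\{T<h(0,y)\}$, and (\ref{core}) follows by $\ep$-regularity.\hfill$\Box$

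\subsection{Computation of the term of order $4/3$.}

To a set $E$ we associate the function
\[
g_E(r,y):=\frac1{|\Sigma|\,r^4}\int_{|x|=r}({\mathbf 1}_E-{\mathbf 1}_{E_0})(x,y)\ d{\mathcal H}^7(x)\ .
\]
If $E$ is $e$-flat then $|g_E|\lesssim e$, by (\ref{T1}). In the situation of Proposition~\ref{pr-first}, $g_{E_i}/e_i\to h$ boundedly and almost everywhere. The next result measures the failure of $g_{E_i}$ to be harmonic.

\begin{Prop}
\label{pr-second}
For every smooth function $\chi(r,y)$ with compact support in the unit ball of $\R^3\times\R^k$,
\[
\lim_{i\to\infty}\ e_i^{-4/3}\int g_{E_i}\,{\mathcal D}\chi\ d\mu=\int_{\R^k}\chi(0,y)\,F\big(h(0,y)\big)\ dy\ .
\]
\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-second}.} We drop the index $i$. Fix $R\ge2R_0$ and let $r_0:=R\,e^{1/3}$. The region $r<r_0$ contributes $O(R^3e^2)$ to the integral.

For $r\ge r_0$ let $\tilde g$ be the mean of $r^2u$ over $\Sigma$. By (\ref{graph}), $|g_E-\tilde g|\lesssim e^2r^{-3}$. So replacing $g_E$ by $\tilde g$ changes the integral by $O(e^2|\log e|)$. The minimal surface equation gives
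\[
|Lu|\lesssim r^{-3}\big(|u|+r|\nabla u|+r^2|\nabla^2u|\big)^2\lesssim e^2r^{-7}\ .
\]
Hence $|{\mathcal D}\tilde g|\lesssim e^2r^{-5}$, and $\int_{r>r_0}|\chi\,{\mathcal D}\tilde g|\,d\mu\lesssim e^{4/3}R^{-2}$. Green's formula yields
\[
\int_{r>r_0}\tilde g\,{\mathcal D}\chi\ d\mu=\int_{\R^k}r_0^2\,\big(\chi\,\p_r\tilde g-\tilde g\,\p_r\chi\big)(r_0,y)\ dy+O(e^{4/3}R^{-2})\ .
\]
Since $|\p_r\chi|\lesssim r$, the term containing $\p_r\chi$ is $O(R^3e^2)$. For fixed $R$, the function $e^{-4/3}r_0^2\,\p_r\tilde g(r_0,y)$ is bounded because of (\ref{graph}). By (\ref{core}) and (\ref{leaf}) it converges, for each $y$, to $F(h(0,y))+O(R^{-2})$. We let $i\to\infty$ and then $R\to\infty$.\hfill$\Box$

\subsection{The variation of the cubic coefficient between two scales.}

Write $d\mu=s^{k+2}\,ds\,d\varsigma$ in polar coordinates, with $s=|z|$. We equip the cubic forms with the scalar product $\langle P,Q\rangle:=\int h_Ph_Q\,d\varsigma$ and the norm $\|\cdot\|$. Fix a smooth $\omega\ge0$, supported in $(1/4,1/2)$, with $\int\omega\,s^{k+8}\,ds=1$. The {\it cubic coefficient} $\Pi(E)$ is the cubic form defined by
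\be
\label{Pi}
\langle\Pi(E),Q\rangle:=\int g_E\,h_Q\,\omega(|z|)\ d\mu=\int_{\R^{8+k}}({\mathbf 1}_E-{\mathbf 1}_{E_0})\,\Phi_Q\ ,\qquad\Phi_Q:=\frac{h_Q\,\omega(|z|)}{|\Sigma|\,r^2}\ .
\ee
In the situation of Proposition~\ref{pr-first}, $\Pi(E_i)/e_i$ converges to the cubic term of the Taylor series of $h(0,\cdot)$.

\begin{Prop}
\label{pr-cubic}
Let $0<\theta<1$. There is a smooth function $m(s)\ge0$, vanishing for $s\ge1/2$, such that in the situation of Proposition~\ref{pr-first}
\be
\label{drift}
\lim_{i\to\infty}e_i^{-4/3}\,\big\langle\Pi(E_i)-\Pi(\theta^{-1}E_i),Q\big\rangle=\int_{\R^k}m(|y|)\,Q(y)\,F\big(h(0,y)\big)\ dy\ .
\ee
If $h=h_P$, the right-hand side equals
\be
\label{drift2}
\frac{\beta\,|\log\theta|}{k+7}\int_{S^{k-1}}Q\,P\,|P|^{1/3}\ .
\ee
Finally, if $E$ is $e$-flat in $B_1$ and $R$ is a rotation with $|R-I|\lesssim e$, then
\be
\label{rot}
\|\Pi(RE)-\Pi(E)\|\lesssim e^2\ .
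\ee
\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-cubic}.} Let $W(s):=\int_0^s\omega\,t^{k+8}\,dt$ and
\[
m(s):=\int_s^\infty\big(W(t/\theta)-W(t)\big)\,t^{-k-8}\ dt\ .
\]
This function is constant near $0$ and vanishes for $s\ge1/2$. Moreover
\[
{\mathcal D}(m\,h_Q)=\Big(m''+\frac{k+8}s\,m'\Big)h_Q=\big(\omega(s)-\theta^{-k-9}\omega(s/\theta)\big)\,h_Q\ .
\]
Since $g_{\theta^{-1}E}(z)=\theta^{-3}g_E(\theta z)$, the limit (\ref{drift}) is Proposition~\ref{pr-second} with $\chi=m\,h_Q$.

If $h=h_P$, only the odd part of $F$ contributes, because $P$ and $Q$ are odd. The radial integral is
\[
\int_0^\infty m\,s^{k+6}\,ds=\frac1{k+7}\int_0^\infty\big(W(s/\theta)-W(s)\big)\frac{ds}s=\frac{|\log\theta|}{k+7}\ .
\]
This gives (\ref{drift2}).

The function $\Phi_Q$ is odd and $E_0=-E_0$, so $\int_{E_0}\Phi_Q\circ R=0$ for every rotation $R$. Therefore
\[
\langle\Pi(RE)-\Pi(E),Q\rangle=\int({\mathbf 1}_E-{\mathbf 1}_{E_0})(\Phi_Q\circ R-\Phi_Q)\ .
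\]
As $T$ is locally Lipschitz, the rotations on a shortest path from $I$ to $R$ map $\{|T|\le e\}\cap B_1$ into $\{|T|\le K'e\}$ for a constant $K'$. For $\|Q\|=1$ the integral is thus at most a constant times
\[
e\int_{\{|T|\le K'e\}\cap B_1}r^{-3}\ \lesssim\ e\int_0^1r^{-3}\,e\,r^4\,dr\ \lesssim\ e^2\ .
\]
\hfill$\Box$

\section{The rate of convergence to the cylinder.}

\subsection{Proof of theorem~\ref{th-2}.}

Replacing $E$ by its complement if necessary, we assume $\rho^{-1}E\to E_0$. Let $N(\rho)$ be the least $e$ such that $R(\rho^{-1}E)$ is $e$-flat in $B_1$ for some rotation $R$. Then $N(\rho)\to0$. If $N$ vanishes at some scale, then $M=\CC$ near the origin and i) holds. So we assume $N>0$.

Let ${\mathbf G}$ be the group of rotations preserving $E_0$. It preserves $T$. The volume of $(RE_0\,\triangle\,E_0)\cap B_1$ is comparable to $\dist(R,{\mathbf G})$, and the volume of $\{|T|\le e\}\cap B_1$ is $O(e)$. Hence, if a set and its image by $R$ are both $e$-flat in a fixed ball centered at $0$, then
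\be
\label{frames}
\dist(R,{\mathbf G})\lesssim e\ .
\ee
For a Jacobi field $U$ define
\[
n(U,s):=\min_A\ s^{-3}\sup_{B_s}r^2|U+U_A|\ ,\qquad[U]_s^2:=\min_A\ s^{-k-9}\int_{\CC\cap B_s}(U+U_A)^2\ .
\]
By (\ref{L2}) and the orthogonal expansion,
\be
\label{norms}
[U]_s\lesssim n(U,s)\lesssim[U]_{2s}\ ,\qquad[U]_s^2=\sum_dc_d^2\,s^{2(d-1)}\ ,
\ee
where the degrees $d$ lie in the set (\ref{degrees}).

Suppose that rotated copies of $\rho_i^{-1}E$ have the blow-up $U$ in $B_S$ with respect to $e_i$. A further rotation $\exp(e_iA+o(e_i))$ changes the blow-up into $U+U_A$. So Proposition~\ref{pr-first} and (\ref{frames}) give
\be
\label{Nconv}
N(s\rho_i)/e_i\ \longrightarrow\ n(U,s)\qquad\mbox{for }0<s<S\ .
\ee

\noindent{\bf Step 1 : three scales.} Let $0<\theta\le1/4$ and $N_j:=N(\theta^j)$. We claim that, if $\theta$ is small, then for $\alpha=\pm1/5$ and all large $j$
\be
\label{three}
N_{j+1}\ge\theta^\alpha N_j\quad\Longrightarrow\quad N_{j+2}\ge\theta^\alpha N_{j+1}\ .
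\ee
If not, a blow-up with respect to $N_j$ gives $U$ in $B_1$ with
\[
[U]_1\lesssim1\ ,\qquad n_1:=n(U,\theta)\ge\theta^\alpha\ ,\qquad n(U,\theta^2)\le\theta^\alpha n_1\ .
\]
Every degree satisfies $|d-1-\alpha|\ge1/5$. We split the sum in (\ref{norms}) according to the sign of $d-1-\alpha$ and obtain
\[
n_1\lesssim[U]_{2\theta}\lesssim\theta^{\alpha+1/5}\,[U]_1+\theta^{-\alpha+1/5}\,[U]_{\theta^2}\lesssim\theta^{1/5}\,n_1\ .
\]
The constants do not depend on $\theta$, so this is a contradiction for small $\theta$. We fix such a $\theta$.

Since $N_j\to0$, (\ref{three}) with $\alpha=-1/5$ forces $N_{j+1}<\theta^{-1/5}N_j$ for all large $j$. Choose rotations $R_j$ such that $E_j:=R_j\theta^{-j}E$ is $N_j$-flat in $B_1$. By (\ref{frames}) we can arrange $|R_{j+1}-R_j|\lesssim N_j$.

Suppose that $N_{j+1}<\theta^{1/5}N_j$ for all large $j$. Then $R_j$ converges, with an error $O(\theta^{j/5})$, to a limit which must lie in ${\mathbf G}$. So $\rho^{-1}E$ is $O(\rho^{1/5})$-flat in $B_1$. By (\ref{T1}) we have $\dist(\cdot,\CC)\lesssim|T|^{1/3}$, and i) holds. Otherwise (\ref{three}) gives
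\be
\label{slow}
\theta^{1/5}N_j\le N_{j+1}\le\theta^{-1/5}N_j\qquad\mbox{for all large }j\ ,
\ee
which we assume from now on.

\medskip
\noindent{\bf Step 2 : the evolution of the cubic coefficient.} By (\ref{slow}), $E_j$ is $O(N_j)$-flat in every fixed ball. So every subsequence has a further subsequence with a blow-up $U$, with respect to $N_j$, defined on the whole of $\CC$. By (\ref{Nconv}), $n(U,1)=1$ and $n(U,\theta^l)\le\theta^{-|l|/5}$ for all $l\in{\mathbb Z}$. By (\ref{degrees}) and (\ref{norms}), only the degree one is present:
\[
U=U_A+r^{-2}h_P\ ,\qquad\|P\|\asymp1\ .
\]
Let $P_j:=\Pi(E_j)$. Along the subsequence $P_j/N_j\to P$. It follows that $\|P_j\|\asymp N_j$. Since $E_{j+1}=R_{j+1}R_j^{-1}\theta^{-1}E_j$, Proposition~\ref{pr-cubic} gives, uniformly for $\|Q\|=1$,
\be
\label{ode}
\langle P_j-P_{j+1},Q\rangle=\frac{\beta\,|\log\theta|}{k+7}\int_{S^{k-1}}Q\,P_j|P_j|^{1/3}+o\big(\|P_j\|^{4/3}\big)\ .
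\ee
We take $Q=P_j/\|P_j\|$ and use $\beta>0$. This gives $\|P_j\|-\|P_{j+1}\|\asymp\|P_j\|^{4/3}$. The increments of $\|P_j\|^{-1/3}$ are thus comparable to 1, and
\[
N_j\asymp\|P_j\|\asymp j^{-3}\ .
\]
In particular $R_j$ converges to an element of ${\mathbf G}$. Composing with its inverse, we may assume $|R_j-I|\lesssim j^{-2}$.

\medskip
\noindent{\bf Step 3 : the distance and the density.} By flatness, $\p E_j\cap B_1$ lies within $O(j^{-1})$ of $\CC$. Choose $y_j$ with $|y_j|=\theta/2$ and $|P_j(y_j)|\gtrsim j^{-3}$. By (\ref{core}), $\p E_j$ has points near $(0,y_j)$ at distance $\gtrsim j^{-1}$ from $\CC$. The rotations $R_j$ move points by $O(j^{-2})$ only. Hence $d_M(\rho)\asymp|\log\rho|^{-1}$.

By (\ref{Pi}) and the divergence theorem,
\[
\Big|s\frac d{ds}\langle\Pi(sE_j),Q\rangle\Big|\le\int_{s\,\p E_j}|\Phi_Q|\,|z\cdot\nu|\ .
\]
The part of a minimizing boundary in $B_{1/2}\cap\{r<t\}$ has area $O(t^7)$, because it is covered by $O(t^{-k})$ balls of radius $2t$. So $\Phi_Q$ is bounded in $L^2(s\,\p E_j)$. We integrate over $1\le s\le\theta^{-1}$, and use the Cauchy--Schwarz inequality and the monotonicity formula. This gives
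\[
j^{-8}\asymp\|\Pi(E_j)-\Pi(\theta^{-1}E_j)\|^2\lesssim\Theta_M(\theta^j)-\Theta_M(\theta^{j+2})\ .
\]
Summing over the scales below $\rho$ completes the proof of ii).

\medskip
\noindent{\bf Step 4 : the case $k=1$.} Write $P_j=a_jy^3$. For $(r,y)=(\sin t,\cos t)$ we have $h_{y^3}=\sin4t/(4\sin t)$ and $d\varsigma=\sin^2t\,dt$ on $(0,\pi)$. So $\|y^3\|^2=\pi/32$, and (\ref{ode}) reads
\[
a_j-a_{j+1}=\Big(\frac{8\beta}\pi|\log\theta|+o(1)\Big)\,a_j|a_j|^{1/3}\ .
\]
The sign of $a_j$ is eventually constant. After possibly reflecting $y$ it is positive, and
\[
a_j^{1/3}\sim\frac{3\pi}{8\beta\,j\,|\log\theta|}\ .
\]
We apply (\ref{core}) to $E_j$ at the points of the spine with $\theta\le|y|\le1$. Since $|R_j-I|=o(a_j^{1/3})$, this gives (\ref{profile}). For large $j$, $\p E_j$ is smooth in $B_1\setminus B_\theta$: for $r\gg a_j^{1/3}$ by (\ref{graph}), and for $r\lesssim a_j^{1/3}$ by (\ref{core}). So the singularity is isolated.\hfill$\Box$

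\subsection{Proof of theorem~\ref{th-1}.}

In this subsection $k=1$ and all sets are $G$-invariant. Blow-ups then have the form $r^{-2}h$, and we identify them with $h$. Let
\[
h_l(r,y):=\frac12\int_{-1}^1(y+{\rm i}rt)^l\,dt\ ,\qquad c_l(E):=\frac{\int g_E\,h_l\,\omega\,d\mu}{\int h_l^2\,\omega\,d\mu}\ .
\]
The $h_l$ are the homogeneous harmonic polynomials with $h_l(0,y)=y^l$. They satisfy $|h_l|\le1$ in $B_1$, and $h_3=r^2\phi$. The $c_l$ are continuous for the $L^1$ convergence of sets, and $\Pi(E)=c_3(E)\,y^3$. If $E_i$ has the blow-up $h=\sum\gamma_lh_l$, then
\be
\label{coeff}
c_l(E_i)/e_i\to\gamma_l\ ,\qquad c_l(\theta^{-1}E_i)/e_i\to\theta^{l-3}\gamma_l\qquad\mbox{for }0<\theta<1\ .
\ee
So the modes $l=0,1,2$ grow towards the origin. We shall eliminate them with three parameters in the boundary data.

\subsubsection{A three-parameter family of Plateau problems.}

We choose constants $\theta,\sigma,\eta,\tau$ in this order. First fix $\theta\le1/4$ such that every harmonic function $w$ on $B_1\subset\R^4$ differs on $B_\theta$ from its Taylor polynomial of degree 3 by at most $\frac14\theta^3\sup|w|$. Next fix $\sigma\le\theta/2$ such that every such $w$ satisfies
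\be
\label{sigma}
\sup_{B_\sigma}r^{1/2}|w|\le\frac12\,\sup_{B_{1/2}}r^{1/2}|w|\ .
\ee
This is possible by the mean value property, since $r^{-1/2}$ is integrable. Then fix $0<\eta<\sigma^3$ so small that the right-hand side of (\ref{drift}), with $Q=y^3$, stays between two positive constants whenever $|h-h_3|\le\eta$ in $B_1$. This is possible by (\ref{drift2}), since $\beta>0$. Finally let $\tau:=\eta\theta^3/24$.

Let $\rho_0>0$ be small and $\rho_j:=\theta^j\rho_0$. For $\la=(\la_0,\la_1,\la_2)$ in the closed ball ${\mathcal B}\subset\R^3$ of radius 2 set
\[
p_\la(y):=\sin^3y+\tau\sum_{l=0}^2\la_l\,\rho_0^{3-l}\sin^ly\ ,\qquad h^\la(r,y):=\frac12\int_{-1}^1p_\la(y+{\rm i}rt)\,dt\ .
\]
The function $h^\la$ is harmonic, $2\pi$-periodic in $y$, and invariant under $y\mapsto\pi-y$. Since $6\tau<\sigma^3/8$,
\be
\label{nonzero}
h^\la(0,y)\ne0\qquad\mbox{for }\sigma\rho_0\le|y|\le\pi/2\ .
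\ee
Moreover, uniformly in $B_1$ and in $\la$,
\be
\label{start}
\rho_0^{-3}h^\la(\rho_0\,\cdot)\ \longrightarrow\ h_3+\tau\sum_{l=0}^2\la_lh_l\qquad\mbox{as }\rho_0\to0\ .
\ee

We work in $\Omega:=\{r<1\}\subset\R^8\times(\R/2\pi{\mathbb Z})$. Its boundary is strictly mean convex and does not meet the spine. For small $e>0$ let $\Gamma_\la\subset\p\Omega$ be the normal graph, inside $\p\Omega$, of $e\,h^\la(1,y)$ over $\Sigma\times(\R/2\pi{\mathbb Z})$. We minimize the perimeter among the subsets of $\Omega$ whose trace is the negative side of $\Gamma_\la$. Let ${\mathcal S}_\la$ be the set of minimizers which are invariant under $G$ and under $y\mapsto\pi-y$. We use the following standard facts (see \cite{Gi}, \cite{Al}).
\begin{itemize}
\item Minimizers exist and the union of two minimizers is a minimizer. The largest minimizer therefore belongs to ${\mathcal S}_\la$.
\item The set ${\mathcal X}:=\{(\la,E):\la\in{\mathcal B},\ E\in{\mathcal S}_\la\}$ is compact in ${\mathcal B}\times L^1$.
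\item By comparison with the leaves $H(a)\times\R$, every minimizer is $O(e)$-flat in $\Omega$.
\item As $e\to0$, their boundaries converge to $\CC$ smoothly near $\p\Omega$, up to $\p\Omega$. This follows from Allard's boundary regularity theorem and Schauder estimates.
\end{itemize}
Consequently, if $e_i\to0$, $\la_i\to\la$ and $E_i\in{\mathcal S}_{\la_i}$, then any blow-up of $E_i$ with respect to $e_i$ is harmonic in $\{r<1\}$ and has the boundary values of $h^\la$. So it equals $h^\la$.

For $E\in{\mathcal S}_\la$ we define $a_j(E):=c_3(\rho_j^{-1}E)$ and, when $a_j(E)>0$,
\[
\xi_j(E):=\frac{(c_0,c_1,c_2)(\rho_j^{-1}E)}{\tau\,a_j(E)}\ \in\R^3\ .
\]

\begin{Dfi}
A set $E\in{\mathcal S}_\la$ is good at level $j$ if $a_j:=a_j(E)$ lies in $(0,2e]$ and if, for every $E'\in{\mathcal S}_\la$, the set $\rho_j^{-1}E'$ is $2a_j$-flat in $B_1$ and
\[
|T-a_jh_3|\le\eta\,a_j\qquad\mbox{on }\rho_j^{-1}\p E'\cap B_1\ .
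\]
\hfill$\Box$
\end{Dfi}

\subsubsection{Minimizers with the same boundary agree at first order.}

In the next lemma the levels $j_i$ may be arbitrarily large.

\begin{Lma}
\label{lm-unique}
Let $e_i\to0$ and $E_i,E_i'\in{\mathcal S}_{\la_i}$. Assume that $E_i$ is good at the levels $0,\dots,j_i$. If $\rho_{j_i}^{-1}E_i$ and $\rho_{j_i}^{-1}E_i'$ have the blow-ups $h$ and $h'$ in $B_1$ with respect to $a_{j_i}(E_i)$, then $h=h'$.\hfill$\Box$
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-unique}.} Assume $h\ne h'$. We pass to subsequences freely. Let $M_i$ and $M_i'$ be the two hypersurfaces, with their common boundary $\Gamma_{\la_i}$ included. On $M_i$ consider the continuous function
\[
f_i:=\dist(\cdot,M_i')/\Psi\ ,
\]
extended by $0$ on the spine. Let $z_i=(x_i,y_i)$ be a maximum point. By symmetry we may take $|y_i|\le\pi/2$. Dilations and translations in $y$ only multiply $f_i$ by a constant. We keep the same letters for the rescaled objects.

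Consider any levels $l_i\le j_i$. Dilate by $\rho_{l_i}^{-1}$, put $a:=a_{l_i}(E_i)$, and let $\hat h,\hat h'$ be the two blow-ups with respect to $a$. The hypersurface $M_i'$ separates $\{T>2a\}$ from $\{T<-2a\}$. So, on compact subsets of $B_1$, the points of $M_i$ satisfy
\be
\label{fbound}
\dist(\cdot,M_i')\lesssim\min(a\,r^{-2},a^{1/3})\qquad\mbox{and hence}\qquad f_i\lesssim a\,r^{1/2}\ .
\ee
Together with the smooth convergence away from the spine, this gives
\be
\label{fconv}
f_i/a\ \longrightarrow\ r^{1/2}|\hat h-\hat h'|\qquad\mbox{locally uniformly in }B_1\ .
\ee

We first take $l_i=j_i$. Then (\ref{fconv}) and (\ref{sigma}) show that, before dilation, $|z_i|\ge\sigma\rho_{j_i}$. As $\sigma\le\theta/2$, two possibilities remain.
\begin{itemize}
\item $\sigma\rho_{l_i}\le|z_i|\le\rho_{l_i}/2$ for some $l_i\le j_i$. We then dilate by $\rho_{l_i}^{-1}$ and use the notations above.
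\item $|z_i|\ge\sigma\rho_0$. We then do not dilate, and we put $a:=e_i$. In this case $\hat h=\hat h'=h^\la$, where $\la=\lim\la_i$.
\end{itemize}
Let $z_i\to\hat z$. If $\hat z$ is on the spine, then $\hat h(\hat z)\ne0$. This follows from $|\hat h-h_3|\le\eta<\sigma^3$ in the first case, and from (\ref{nonzero}) in the second.

Let $r_i:=|x_i|>0$. We claim that $r_i^{-1}(M_i-(0,y_i))$ and $r_i^{-1}(M_i'-(0,y_i))$ converge smoothly to one and the same cylinder $H(\alpha)\times\R$ near the point $z_\infty:=\lim\,(x_i/r_i,0)$. If $r_i^3/a\to\infty$, this follows from flatness, with $\alpha=0$. Otherwise $r_i^3\lesssim a$, and $\hat z$ is on the spine. Proposition~\ref{pr-first} gives $r_i^3\gtrsim|T(z_i)|\gtrsim a$. In the first case, (\ref{fbound}) shows that $\max f_i=o(a)$, so $\hat h=\hat h'$ by (\ref{fconv}). Thus $\hat h=\hat h'$ in both cases, and the claim follows from (\ref{core}).

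After this last rescaling, $M_i'$ is near $z_\infty$ the normal graph over $M_i$ of a function $w_i$, with $|w_i|=(1+o(1))\dist(\cdot,M_i')$. It solves a linear elliptic equation whose coefficients converge to those of the Jacobi operator. So $w_i/\max f_i$ converges to a Jacobi field $w$ on a neighborhood of $z_\infty$ in $H(\alpha)\times\R$, and
\[
|w|\le\Psi\ ,\qquad|w(z_\infty)|=\Psi(z_\infty)>0\ .
\]
If $\hat z\in\p\Omega$, the convergence holds up to the boundary, where $w_i=0$. This gives $w(z_\infty)=0$, a contradiction. Otherwise one of the two functions $\Psi\pm w$ has an interior minimum equal to $0$ at $z_\infty$. This is impossible, because $L(\Psi\pm w)<0$ by Lemma~\ref{lm-super}.\hfill$\Box$

\subsubsection{From one level to the next.}

Let $D:=\operatorname{diag}(\theta^{-3},\theta^{-2},\theta^{-1})$.

\begin{Lma}
\label{lm-step}
For $\rho_0$ small, and then $e$ small, the following holds for all $(\la,E)\in{\mathcal X}$ and all $j\ge0$, with constants independent of $\la$, $E$ and $j$.
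\begin{itemize}
\item[i)] $E$ is good at level $0$, and $|\xi_0(E)-\la|\le1/10$.
\item[ii)] If $E$ is good at the levels $0,\dots,j$, then $a_j(E)-a_{j+1}(E)\asymp a_j(E)^{4/3}$. Moreover, for every $E'\in{\mathcal S}_\la$, the vectors $\xi_j(E')$ and $\xi_{j+1}(E')$ are defined and
\[
|\xi_j(E')-\xi_j(E)|\le1/10\ ,\qquad|\xi_{j+1}(E')-D\xi_j(E)|\le1/10\ .
\]
\item[iii)] If in addition $|\xi_j(E)|\le1$, then $E$ is good at level $j+1$.
\end{itemize}
\hfill$\Box$
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-step}.} Since the blow-up in $\Omega$ is $h^\la$, statement i) follows from (\ref{start}), (\ref{coeff}) and Proposition~\ref{pr-first}. This fixes $\rho_0$.

Suppose that ii) or iii) fails along a sequence $e_i\to0$, with data $\la_i,E_i,E_i'$ and $j=j_i$. By Lemma~\ref{lm-unique}, along a subsequence $\rho_j^{-1}E_i$ and $\rho_j^{-1}E_i'$ have the same blow-up $h=\sum\gamma_lh_l$ with respect to $a_j(E_i)$. It satisfies $|h-h_3|\le\eta$ and $\gamma_3=1$. Let $\gamma:=(\gamma_0,\gamma_1,\gamma_2)$. By (\ref{coeff}), the numbers $a_j(E_i')$, $a_{j+1}(E_i')$ and $a_{j+1}(E_i)$ are all asymptotic to $a_j(E_i)$, and
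\[
\xi_j(E_i)\to\gamma/\tau\ ,\qquad\xi_j(E_i')\to\gamma/\tau\ ,\qquad\xi_{j+1}(E_i')\to D\gamma/\tau\ .
\]
The two-sided bound on $a_j-a_{j+1}$ follows from (\ref{drift}) and the choice of $\eta$. So ii) holds for large $i$.

If $|\xi_j(E_i)|\le1$, then $|\gamma|\le\tau$. By the choice of $\theta$, applied to $h-h_3$,
\[
|\theta^{-3}h(\theta\,\cdot)-h_3|\le3\tau\theta^{-3}+\eta/4\le\eta/2\qquad\mbox{in }B_1\ .
\]
By Proposition~\ref{pr-first}, $\rho_{j+1}^{-1}E_i'$ satisfies the conditions of level $j+1$ for large $i$. We also have $0<a_{j+1}(E_i)<a_j(E_i)\le2e_i$. This contradicts the choice of the sequence.\hfill$\Box$

\subsubsection{The choice of the parameters.}

Fix $\rho_0$ and $e$ as in Lemma~\ref{lm-step}. Let ${\mathcal X}_0:={\mathcal X}$ and
\[
{\mathcal X}_{j+1}:=\{(\la,E)\in{\mathcal X}_j\ :\ |\xi_j(E)|\le1\}\ .
\]
By induction, the elements of ${\mathcal X}_j$ are good at the levels $0,\dots,j$, the map $\xi_j$ is continuous on ${\mathcal X}_j$, and ${\mathcal X}_j$ is compact. We claim that no ${\mathcal X}_j$ is empty.

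Suppose the contrary. Then the set of exit data
\[
{\mathcal Y}:=\bigcup_j\ \big\{(\la,\xi_j(E))\ :\ (\la,E)\in{\mathcal X}_j\ ,\ |\xi_j(E)|\ge1\big\}
\]
is a finite union of compact sets, and each fiber ${\mathcal Y}_\la$, $\la\in{\mathcal B}$, is non-empty. Given $\la$, choose $v=\xi_j(E)\in{\mathcal Y}_\la$ with $j$ minimal. Let $\xi=\xi_{j'}(E')$ be any element of ${\mathcal Y}_\la$. We apply Lemma~\ref{lm-step} ii). If $j'=j$, then $|\xi-v|\le1/10$. If $j'>j$, then $|\xi_{j+1}(E')|\ge4|v|-1/10>1$, so $j'=j+1$ and $|\xi-Dv|\le1/10$. In both cases $\xi\cdot v>0$.

Lemma~\ref{lma-2} then gives $\la$ with $|\la|=2$ and $\xi\cdot\la<0$ for all $\xi\in{\mathcal Y}_\la$. But for $E\in{\mathcal S}_\la$, Lemma~\ref{lm-step} i) shows that $\xi_0(E)\in{\mathcal Y}_\la$ and $\xi_0(E)\cdot\la>0$. This contradiction proves the claim.

By compactness there is $(\la,E)\in\bigcap_j{\mathcal X}_j$. The set $E$ is good at all levels. By Lemma~\ref{lm-step} ii) we have $a_j-a_{j+1}\asymp a_j^{4/3}$, hence $a_j\asymp j^{-3}$. Let $M$ be $\p E\cap B_{1/2}$, viewed in $\R^9$. Since $\rho_j^{-1}E$ is $2a_j$-flat in $B_1$, $M$ converges to $C\times\R$ at the origin. By (\ref{T1}), $\rho_j^{-1}E$ is also $O(d_M(\rho_j))$-flat in $B_1$, so $a_j\lesssim d_M(\rho_j)$. This excludes case i) of Theorem~\ref{th-2}. Hence case ii) holds, and the restriction of $M$ to a small ball satisfies the conclusions of Theorem~\ref{th-1}.\hfill$\Box$

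\appendix
\section{Appendix}

We prove here the two elementary lemmas used above.

\begin{Lma}
\label{lma-1}
Let $M$ be a smooth minimal hypersurface near $z$. Let $S$ be a hypersurface with a second order Taylor expansion at $w$. Assume that $(z,w)$ is a local minimum of the distance on $M\times S$, with value $d>0$. Then, at $w$,
\[
|{\mathbf H}_S|\ge\frac{d\,|A_S|^2}{1+d\,|A_S|}\ .
\]
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lma-1}.} Both tangent planes are orthogonal to $\nu:=(z-w)/d$. In the direction $\nu$, write $M$ near $z$ as the graph of $\frac12B(Y,Y)+o(|Y|^2)$, with $\operatorname{tr}B=0$. Write $S$ near $w$ as the graph of $-\frac12A_S(X,X)+o(|X|^2)$. The minimality of the distance gives
\[
|X-Y|^2+d\,A_S(X,X)+d\,B(Y,Y)\ge0\ .
\]
Let $\kappa_i$ be the eigenvalues of $d\,A_S$, with orthonormal eigenvectors $Y_i$. We take $Y=Y_i$, $X=t_iY_i$ and sum over $i$. This gives $\sum[(1-t_i)^2+\kappa_it_i^2]\ge0$ for all real $t_i$. Hence $\kappa_i>-1$, and minimizing in $t_i$ gives $\sum\kappa_i/(1+\kappa_i)\ge0$. Therefore
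\[
\sum\kappa_i\ \ge\ \sum\frac{\kappa_i^2}{1+\kappa_i}\ \ge\ \frac{|\kappa|^2}{1+|\kappa|}\ .
\]
\hfill$\Box$

\begin{Lma}
\label{lma-2}
Let ${\mathcal B}\subset\R^n$ be the closed ball of radius 2 centered at $0$, and let ${\mathcal Y}\subset{\mathcal B}\times\R^n$ be compact. Assume that each fiber ${\mathcal Y}_\la$ is non-empty and lies in an open half-space $\{\xi\cdot v_\la>0\}$. Then there is $\la\in\p{\mathcal B}$ such that $\xi\cdot\la<0$ for all $\xi\in{\mathcal Y}_\la$.
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lma-2}.} By compactness, $\xi\cdot v_\la>0$ also holds on the fibers near $\la$. A partition of unity gives a continuous map $v$ with $\xi\cdot v(\la)>0$ for all $(\la,\xi)\in{\mathcal Y}$. In particular $v$ does not vanish. By Brouwer's theorem the map $-2v/|v|$ has a fixed point, which is the required $\la$.\hfill$\Box$

\begin{thebibliography}{FTW}
\bibitem[AS]{AS} D. Adams, L. Simon, {\it Rates of asymptotic convergence near isolated singularities of geometric extrema}, Indiana Univ. Math. J. 37 (1988), 225--254.
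\bibitem[Al]{Al} W. K. Allard, {\it On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.
\bibitem[AA]{AA} W. K. Allard, F. J. Almgren, {\it On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.
\bibitem[BDG]{BDG} E. Bombieri, E. De Giorgi, E. Giusti, {\it Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.
\bibitem[FTW]{FTW} B. Firester, R. Tsiamis, Y. Wang, {\it Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, arXiv:2507.22373.
\bibitem[Gi]{Gi} E. Giusti, {\it Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.
\bibitem[HaS]{HaS} A. Halavati, L. Spolaor, {\it On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.
\bibitem[HS]{HS} R. Hardt, L. Simon, {\it Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.
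\bibitem[Si1]{Si1} L. Simon, {\it Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.
\bibitem[Si2]{Si2} L. Simon, {\it Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994), 1--33.
\bibitem[Sz1]{Sz1} G. Sz\'ekelyhidi, {\it Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem[Sz2]{Sz2} G. Sz\'ekelyhidi, {\it Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.
\bibitem[Ve]{Ve} J. J. L. Vel\'azquez, {\it Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 595--628.
\bibitem[P1]{U} {\it Uniqueness of the tangent cone $C_{3,3}\times\R^k$}, preprint, arXiv:2612.27715.
\bibitem[P2]{V} {\it Cylindrical Simons cones at singular points and at infinity}, preprint, arXiv:2612.29313.
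\end{thebibliography}
\end{document}
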